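\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hW}{\widehat W}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\cq}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title{\bf THE TOPOLOGY OF SPATIAL L\'EVY TREES:\\ CUT POINTS AND THE MENGER SPONGE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the range of super-Brownian motion with stable branching, which is the image in $\R^d$ of a stable L\'evy tree under Brownian motion indexed by the tree. For quadratic branching, the range is known to be a tree when $d\geq 8$ and to contain loops otherwise. We prove that in dimension six it is almost everywhere homeomorphic to the Menger sponge. In dimension seven it has a dense set of cut points, whose Hausdorff dimension lies strictly between $0$ and $1$. For branching of index $\gamma\in(1,2]$, and with $D=2\gamma/(\gamma-1)$, the range is a Menger sponge when $3D/2\leq d\leq 2D-2$, and it has cut points when $d\geq 2D-2/\gamma$. The proofs rest on the exact computation of an intersection exponent for spatial trees.
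\end{abstract}

\section{Introduction.}

This article deals with the shape of the random compact set obtained by embedding a L\'evy tree in $\R^d$ with Brownian motion. In \cite{DLG05}, Duquesne and Le Gall realized L\'evy trees as random $\R$-trees, attached spatial positions to their vertices, and deduced the Hausdorff dimension of the range of super-Brownian motion from that of the tree. We ask how much of the tree itself survives in the range. We identify the range up to homeomorphism in an interval of dimensions where it is not a tree, and we locate the dimension at which its cut points disappear.

Let $\T$ be the L\'evy tree with branching mechanism $\psi(u)=u^\gamma$, where $1<\gamma\leq2$. Let $(W_\sigma,\sigma\in\T)$ be $d$-dimensional Brownian motion indexed by $\T$ and started from $x$, and write $\N_x$ for the $\sigma$-finite law of $(\T,W)$. The set $\cR=W(\T)$ is the range of super-Brownian motion under its excursion measure. Its Hausdorff dimension is $D\wedge d$, where
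$$D=\frac{2\gamma}{\gamma-1}.$$
Spatial trees describe scaling limits of critical branching random walks (see e.g.\ \cite{DR}). For $\gamma=2$, the set $\cR$ is also the scaling limit of critical percolation clusters in high dimension \cite{BH,CCFK}.

In the quadratic case $\gamma=2$, it is known from Dawson, Iscoe and Perkins \cite{DIP} and Perkins \cite{Per90} that double points exist if and only if $d\leq7$. When $d\geq8$, the range is therefore homeomorphic to the Brownian tree. When $d\leq7$, loops appear at every scale. We know of no earlier result on the topological type of $\cR$ or on its cut points in these dimensions.

Recall that $z$ is a \emph{cut point} of $\cR$ if $\cR\setminus\{z\}$ is disconnected. It is a \emph{local cut point} if $U\setminus\{z\}$ is disconnected for some connected open neighborhood $U$ of $z$ in $\cR$. The Menger sponge is the classical fractal subset of the unit cube that contains a homeomorphic copy of every one-dimensional compact metric space. In the quadratic case, we prove that the following holds $\N_0$ a.e.\ (Corollary \ref{quadratic}).
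\begin{itemize}
\item If $d=6$, the range is homeomorphic to the Menger sponge.
\item If $d=7$, the range has topological dimension one and a dense set of cut points. The Hausdorff dimension of this set is a constant in $(0,1)$.
\end{itemize}
For general $\gamma$, the range is a tree when $d\geq 2D$. Theorem \ref{main} shows that
\begin{eqnarray*}
\cR\hbox{ is homeomorphic to the Menger sponge}&\hbox{if}&3D/2\leq d\leq 2D-2,\\
\cR\hbox{ has a dense set of cut points}&\hbox{if}&2D-2/\gamma\leq d<2D.
\end{eqnarray*}
For instance, $\gamma=3/2$ gives the sponge for $d=9,10$, cut points for $d=11$, and a tree for $d\geq12$. Whenever $2D$ is an integer, every dimension $d\geq 3D/2$ is covered. For other values of $\gamma$, at most one such dimension is left undecided. We do not determine the topological type of $\cR$ when $d<3D/2$.

Let us explain the method. Seen from a typical vertex, a spatial tree is a Brownian path decorated with subtrees on its left and on its right. Two independent decorated paths started at distance $r$ avoid each other for a unit time with probability about $r^\xi$, for some exponent $\xi$. Cut points exist if $\xi<2$ and do not exist if $\xi>2$. We cannot compute $\xi$. However, if one of the two paths keeps only its left subtrees, the corresponding exponent is exactly $2D-d$. The reason is that the contour of a tree that meets a given set has exactly one first hitting time of this set. Comparing the two problems, we obtain
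\begin{equation}\label{introxi}
2D-d\ <\ \xi\ <\ \gamma\,(2D-d).
\end{equation}
In the quadratic case this reads $2<\xi<4$ for $d=6$ and $1<\xi<2$ for $d=7$. Thus both conclusions depend on the inequalities being strict. The lower bound in (\ref{introxi}) also shows that two parts of the tree never touch at an isolated point. Together with an argument from dimension theory, this allows us to apply Anderson's characterization of the Menger sponge \cite{And}.

The probabilistic part of our work is modeled on the theory of Brownian cut points, whose existence in the plane and in space is due to Burdzy \cite{Bur}. Lawler computed the exponent for one path avoiding two others \cite{Law89}, expressed the dimension of cut times in terms of an intersection exponent \cite{Law96}, and proved strict concavity of these exponents \cite{Law98}. One-sided trees appear in the study of hitting probabilities by Le Gall \cite{LG94} and Zhu \cite{Zhu}. The closest earlier result that we know is due to Baran \cite{Bar}, who found the order of the one-sided non-intersection probability for branching random walks in the critical dimension $8$. Topological characterization theorems were used to identify the Brownian map by Le Gall and Paulin \cite{LGP}, and the stable carpets by Curien, Miermont and Riera \cite{CMR}.

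Section 2 collects the facts we need about spatial trees and describes their multiple points. Section 3 is devoted to intersection exponents. In Section 4 we apply them to cut times and to isolated intersections. The topology of the range is determined in Section 5, which ends with some open problems.

\section{Spatial trees}

Unless otherwise stated, we assume that
\begin{equation}\label{hyp}
3D/2\leq d<2D,
\end{equation}
and we set $\kappa=2D-d$. Since $D\geq4$, we have $d\geq D+2\geq 6$ and $0<\kappa\leq d-D$. Note also that $(D-2)(\gamma-1)=2$.

We write $\cH^a$ for the $a$-dimensional Hausdorff measure and $g_t$ for the centered Gaussian density on $\R^d$ with covariance $t\,{\rm Id}$. Completing the square gives
\begin{equation}\label{gauss}
g_s(y-x)\leq (t/s)^{d/2}\,e^{|x|^2/2(t-s)}\,g_t(y),\qquad 0<s<t.
\end{equation}
The constants $c,C>0$ may change from line to line and never depend on the small parameter $\eps$.

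\subsection{Known properties}

Under $\N_x$, the tree $\T$ is coded by the height process $(H_s,0\leq s\leq\zeta)$. We denote the projection from $[0,\zeta]$ onto $\T$ by $p_H$, the root by $\rho$, and the height of a vertex by $|\sigma|$. The mass measure ${\bf m}$ is the image of Lebesgue measure under $p_H$, and it has full support. We put $\hW_s=W_{p_H(s)}$ and let ${\cal Z}$ be the image of ${\bf m}$ under $W$. A leaf is a vertex with no strict descendant. The other vertices form the skeleton. The set $\T\setminus\{\rho\}$ is connected, because $H>0$ on $(0,\zeta)$.

We use the following results.

\smallskip
\noindent{\bf (A)} \cite{DLG02,DLG05} If tree distances are multiplied by $c$, positions by $c^{1/2}$ and masses by $c^{D/2}$, then $\N_0$ becomes $c^{1/(\gamma-1)}\N_0$. We have $\N_x(\sup H>a)<\infty$ for $a>0$, and
$$\N_x(1-e^{-\lambda\zeta})=\lambda^{1/\gamma},\qquad \N_x(\langle{\cal Z},f\rangle)=\int_0^\infty g_t*f(x)\,dt.$$

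\noindent{\bf (B)} For every $\beta<1/D$, the function $H$ is $2\beta$-H\"older \cite[Theorem 1.4.4]{DLG02}, and $\hW$ is $\beta$-H\"older \cite[Lemma 6.4]{DLG05}. The Hausdorff dimension of $\cR$ is $D$ \cite[Theorem 6.3]{DLG05}.

\smallskip
\noindent{\bf (C)} \cite[Theorem 4.2]{DLG05} Let $q>0$. Given the spatial tree below level $q$, the spatial subtrees above this level form a Poisson measure with intensity $\ell^q(d\sigma)\N_{W_\sigma}(d\omega)$, where $\ell^q$ is the local time at level $q$.

\smallskip
\noindent{\bf (D)} For $K\subset\R^d$, set $u_K(x)=\N_x(\cR\cap K\ne\varnothing)$. Say that $K$ is polar if, for every $x$, we have $\cR\cap K\subset\{x\}$, $\N_x$ a.e. By Dynkin \cite{Dyn}, a compact set is polar if and only if its Bessel capacity $C_{2,D/2}$ vanishes. If it is not polar, then $u_K>0$ everywhere. By \cite[Section 5.1]{AH}, a $\sigma$-compact set is therefore polar if it has $\sigma$-finite $\cH^{d-D}$ measure, and non-polar if its Hausdorff dimension exceeds $d-D$.

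For compact $K$, the function $u_K$ is finite and solves $\frac12\Delta u=u^\gamma$ outside $K$, and it vanishes at infinity \cite{Dyn}. Scaling and comparison with a harmonic function give
\begin{equation}\label{ball}
u_{\overline B(z,r)}(x)\leq C\,r^{d-D}\,|x-z|^{2-d}\qquad\hbox{if }|x-z|\geq 2r.
\end{equation}

Let $K$ have $\sigma$-finite $\cH^a$ measure, with $a\geq d-D$. Cover $K$ by small balls and apply (\ref{ball}) and Fatou's lemma. This shows that
\begin{equation}\label{cover}
(K\cap\cR)\setminus\{x\}\hbox{ has $\sigma$-finite }\cH^{a-(d-D)}\hbox{ measure},\quad\N_x\hbox{ a.e.}
\end{equation}

\subsection{Decorated paths}

Let $B$ be a Brownian motion started from $0$. Let $(U^1,U^2)$ be an independent subordinator with Laplace exponent $(\lambda_1^\gamma-\lambda_2^\gamma)/(\lambda_1-\lambda_2)$. Given these processes, take two independent Poisson measures with intensities $dU^1_t\,\N_{B_t}(d\omega)$ and $dU^2_t\,\N_{B_t}(d\omega)$. Their atoms are the \emph{left} and the \emph{right} trees. We call the whole object a \emph{decorated path}.

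The trees grafted at a given time form a \emph{bush}. Given $B$, the bushes form a Poisson point process. For $\gamma=2$ each bush is a single tree, and for $\gamma<2$ the bushes correspond to the jumps of $(U^1,U^2)$. Up to translation, the pieces of a decorated path over disjoint time intervals are independent, and their laws are invariant under time shifts and time reversal. By (A), the decorated path is also invariant under Brownian scaling.

The subordinators $U^1$ and $U^2$ have exponent $\lambda^{\gamma-1}$, and their sum has exponent $\gamma\lambda^{\gamma-1}$. Hence, for $f\geq0$ and an interval $I$,
\begin{equation}\label{laplace}
E\Big[\exp\Big(-\sum_{t_i\in I}f(\omega_i)\Big)\,\Big|\,B\Big]=\exp\Big(-\theta\int_I\N_{B_t}(1-e^{-f})^{\gamma-1}\,dt\Big).
\end{equation}
Here $\theta=1$ if the sum runs over the trees $\omega_i$ of one side, and $\theta=\gamma$ if it runs over all trees.

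Let $\cR(I)$ be the union of $B(I)$ and of the ranges of all trees grafted at times in $I$. Define $\cR^\ell(I)$ in the same way using left trees only. These sets are compact when $I$ is compact. We write $\cR[s,t]$ for $\cR([s,t])$, and so on. Set
$$V_K=(u_K)^{\gamma-1}.$$
By (\ref{laplace}), the conditional probability given $B$ that no tree grafted during $I$ meets $K$ is $\exp(-\theta\int_IV_K(B_t)\,dt)$.

A Brownian arc has finite $\cH^2$ measure, so it is polar because $d-D\geq2$. Moreover, since $d\geq4$, Brownian paths are injective and independent ones do not meet. Consequently, a.s., $B(J)\cap\cR(I)=\varnothing$ whenever $I\cap J=\varnothing$. Likewise, an independent Brownian motion does not meet $\cR(0,\infty)$ at any positive time. We use these facts without further mention.

Decorated paths enter through the decomposition along an ancestral line (\cite{DLG05}, Lemma 3.4 and the proof of Theorem 4.5).

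\smallskip
\noindent{\bf (E)} Under $\N_x(d\omega)\un_{[0,\zeta]}(s)\,ds$, the variable $H_s$ is distributed according to Lebesgue measure on $(0,\infty)$. Given $H_s=a$, the spatial tree read from $p_H(s)$ down to the root is, up to translation, a decorated path on $[0,a]$. The contour visits the left trees before time $s$. It visits the right trees after time $s$, in the order of their grafting times.

\smallskip
Given $\T$, we pick vertices $v_1,v_2,\ldots$ independently according to ${\bf m}/\zeta$. They are dense, and each of them is a leaf. By (E), almost sure properties of decorated paths hold along the ancestral line of every $v_i$. Every vertex of the skeleton lies on one of these lines.

\subsection{Multiple points}

\begin{lemma}\label{multiple}
The following holds $\N_0$ a.e.
\begin{description}
\item{\rm(i)} If $\sigma\ne\sigma'$ and $W_\sigma=W_{\sigma'}$, then $\sigma$ and $\sigma'$ are leaves.
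\item{\rm(ii)} No point of $\R^d$ has three preimages under $W$.
\end{description}
\end{lemma}

\proof If $\omega_i$ is a subtree above level $q$, write $\omega\setminus\omega_i$ for the spatial tree $\omega$ with this subtree removed. By (C) and the Mecke equation \cite[Chapter 4]{LP}, for $F\geq0$,
\begin{equation}\label{mecke}
\N_0\Big(\sum_iF(\omega\setminus\omega_i,\omega_i)\Big)=\N_0\Big(\int\ell^q(d\sigma)\int\N_{W_\sigma}(d\omega')\,F(\omega,\omega')\Big).
\end{equation}
Suppose that $\sigma$ is not an ancestor of any of finitely many given vertices. The map $W$ is not constant on any nontrivial segment. Hence there is a rational level $q$, and a subtree $\omega_i$ above $q$, that contains $\sigma$, contains none of the given vertices, and has its root at a position different from $W_\sigma$. We say that $\omega_i$ isolates $\sigma$.

(i) Suppose that $\sigma'$ is in the skeleton. Exchanging the two vertices if necessary, we may assume that $\sigma$ is not an ancestor of $\sigma'$. Isolate $\sigma$ from $\sigma'$. Then $\sigma'$ is still in the skeleton of $\omega\setminus\omega_i$. The image of the skeleton is contained in countably many Brownian arcs, so it is polar. By (\ref{mecke}), this situation has zero measure.

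(ii) By (\ref{cover}) with $a=d$, the set $\cR$ has $\sigma$-finite $\cH^D$ measure. Every double point belongs to one of the countably many sets $\cR(\omega\setminus\omega_i)\cap\cR(\omega_i)$. By (\ref{mecke}) and (\ref{cover}) with $a=D$, the set of double points has $\sigma$-finite $\cH^\kappa$ measure. It is $\sigma$-compact and $\kappa\leq d-D$, so it is polar. If three vertices had the same image, we could isolate one of them from the other two, and (\ref{mecke}) would again give a contradiction. \cq

\noindent{\bf Remark.} If $d\geq2D$, the set $\cR$ itself is polar. The same argument then shows that $W$ is injective, so that $\cR$ is homeomorphic to $\T$.

\section{Intersection exponents}

Consider two independent decorated paths started from $0$, the second one being indicated by primes. For $\eps\in(0,1]$ and $\theta>0$, set
$$Y_\eps=\int_\eps^1V_{\cR[\eps,1]}(B'_t)\,dt,\qquad p_\theta(\eps)=E[e^{-\theta Y_\eps}],$$
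and put $p_\theta(\eps)=1$ for $\eps>1$. By (\ref{laplace}) and scaling, for $0<s<t$,
\begin{eqnarray*}
P(\cR[s,t]\cap\cR'^{\,\ell}[s,t]=\varnothing)&=&p_1(s/t),\\
P(\cR[s,t]\cap\cR'[s,t]=\varnothing)&=&p_\gamma(s/t).
\end{eqnarray*}
We define
$$\xi=\xi(\gamma,d)=\liminf_{\eps\to0}\frac{\log p_\gamma(\eps)}{\log\sqrt\eps}.$$

\begin{theorem}\label{exponents}
We have
$$\lim_{\eps\to0}\frac{\log p_1(\eps)}{\log\sqrt\eps}=\kappa\qquad\hbox{and}\qquad\kappa<\xi<\gamma\kappa.$$
\end{theorem}

\subsection{A key lemma}

The next lemma says that a positive fraction of all scales contribute to an intersection, outside an event much rarer than the events we study.

\begin{lemma}\label{scales}
Let $F$ be a measurable function of the restrictions of the two decorated paths to $[3/2,2]$. Assume that $F$ is invariant under common translations and that $F>0$ a.s. Let $F_j$ be the value of $F$ after Brownian rescaling of the paths by the time factor $2^{-j}$. Then, for every $M$, there exists $c>0$ such that
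$$P(F_0+\cdots+F_{n-1}\leq cn)\leq 2e^{-Mn},\qquad n\geq1.$$
The same holds if the bushes carry independent identically distributed marks.
\end{lemma}

\proof Let ${\cal G}_j$ be generated by the two paths up to time $2^j$, and set $\Gamma_j=2^{-j/2}(B_{2^j}-B'_{2^j})$. We have $\Gamma_0=\sqrt2N_0$ and $\Gamma_{j+1}=2^{-1/2}\Gamma_j+N_{j+1}$, where the $N_j$ are independent standard Gaussian vectors. Thus $\sum_{j<n}|\Gamma_j|^2\leq C\sum_{j<n}|N_j|^2$. We can therefore choose $A$ such that, for every $n$,
$$P\Big(\sum_{j<n}|\Gamma_j|^2>An\Big)\leq e^{-Mn}.$$
Outside this event, at least $n/2$ indices satisfy $|\Gamma_j|^2\leq2A$.

The rescaled value of $B-B'$ at time $\frac32\,2^j$ has density $g_3$, and its conditional density given ${\cal G}_j$ is $g_1(\cdot-\Gamma_j)$. The variable $F_j$ is a function of this value and of later increments, and it is ${\cal G}_{j+1}$-measurable. By (\ref{gauss}), on $\{|\Gamma_j|^2\leq2A\}$,
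$$P(F_j\leq y\mid{\cal G}_j)\leq \pi(y):=3^{d/2}e^{A/2}P(F\leq y),$$
and $\pi(y)\to0$ as $y\to0$. For small $y$, the probability that at least $n/4$ indices satisfy both $|\Gamma_j|^2\leq2A$ and $F_j\leq y$ is at most $2^n\pi(y)^{n/4}\leq e^{-Mn}$. Outside the two exceptional events, at least $n/4$ indices satisfy $F_j>y$. \cq

By (B) and (D), the set $\cR[3/2,2]$ is not polar, since $D>d-D$. We may thus apply the lemma to $F=\int_{3/2}^2V_{\cR[3/2,2]}(B'_t)\,dt$. We get that, for every $M$, there are $c,C>0$ such that
\begin{equation}\label{many}
P\Big(\int_s^tV_{\cR[s,t]}(B'_r)\,dr\leq c\log(t/s)\Big)\leq C(s/t)^M,\qquad 0<s<t.
\end{equation}

\subsection{The one-sided exponent}

Let $\M=\int_{\R^d}dx\,\N_0\otimes\N_x$. This is a measure on pairs $(\omega,\omega')$ of spatial trees, and $x$ is the position of the second root. We mark one contour time in each tree by setting
$$\M_\eps=\M(d\omega\,d\omega')\,\un_{[0,\zeta]}(s)\un_{[0,\zeta']}(s')\,g_{2\eps}(\hW_s-\hW'_{s'})\,ds\,ds'.$$
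Because of the integration in $x$, the difference $\hW_s-\hW'_{s'}$ has density $g_{2\eps}$ under $\M_\eps$, independently of the shapes of the two marked trees. This is also the density of $B_\eps-B'_\eps$. Hence (E) gives the following description.

\smallskip
\noindent{\bf (F)} Under $\M_\eps$, the pair $(H_s,H'_{s'})$ is distributed according to Lebesgue measure. Given that it equals $(a,a')$, the two marked trees are, up to a common translation, our two decorated paths restricted to $[\eps,\eps+a]$ and $[\eps,\eps+a']$.

\smallskip
Fix $\beta\in(0,1/D)$ and let $L\geq2$. We call a pair of times $(\tau,\tau')$ an \emph{$L$-contact} if
\begin{itemize}
\item $\hW_\tau=\hW'_{\tau'}$, and $H_\tau$ and $H'_{\tau'}$ belong to $[2/L,L/2]$;
\item $\hW,\hW'$ are $\beta$-H\"older and $H,H'$ are $2\beta$-H\"older, all with constant $L$.
\end{itemize}
By (B), any coincidence between non-root vertices is an $L$-contact for large $L$. For $\eps\leq1/(2L^2)$, consider the square
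$$Q=[\tau-\eps^{1/2\beta},\tau)\times[\tau'-\eps^{1/2\beta},\tau').$$
If $(s,s')\in Q$, then $H_s,H'_{s'}\in[1/L,L]$, and the marked vertices lie within tree distance $2L\eps$ of the contact vertices. Moreover $|\hW_s-\hW'_{s'}|\leq2L\sqrt\eps$, so that
\begin{equation}\label{square}
\int_Qg_{2\eps}(\hW_s-\hW'_{s'})\,ds\,ds'\geq c_L\,\eps^{1/\beta-d/2}.
\end{equation}
The exponent $1/\beta-d/2$ decreases to $\kappa/2$ as $\beta\uparrow1/D$.

\medskip
\noindent{\bf Lower bound for $p_1$.} By (B) and (D), the ranges of $\omega$ and $\omega'$ intersect with positive $\M$-measure. Since points are polar, neither range contains the position of the other root, $\M$ a.e. Let $\tau'$ be the first time at which $\hW'$ meets the range of $\omega$, and let $\tau$ be the first time at which $\hW_\tau=\hW'_{\tau'}$. For large $L$, the event $E_L$ that $(\tau,\tau')$ is an $L$-contact has positive measure.

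On $E_L$, for every $(s,s')\in Q$, the set $\hW'([0,s'])$ avoids the range of $\omega$. This set consists of the ancestral line of the marked vertex and of its left trees. By (\ref{square}) and (F),
$$c_L\,\eps^{1/\beta-d/2}\,\M(E_L)\leq L^2\,p_1(L\eps).$$
Since $\beta$ is arbitrary, we get $p_1(\eps)\geq\eps^{\kappa/2+o(1)}$.

\medskip
\noindent{\bf Upper bound for $p_1$.} Fix a small $\delta>0$ and a large $M$, and set
$$\eps_1=\eps^{1-\delta},\qquad\eta=\eps^{(1-2\delta)D/2},\qquad\lambda=\eps^{(d-D)/2+\delta}.$$
Let $\Phi$ be the event that $\hW'$ avoids the range of $\omega$ during $[0,s']$ but meets it during $[s',s'+\eta]$. For given $(\omega,\omega')$, the times $s'$ for which $\Phi$ holds form a set of Lebesgue measure at most $\eta$. Put $m=\int_0^\zeta g_{2\eps}(\hW_s-\hW'_{s'})\,ds$. Integrating first in $s$ and using $\lambda me^{-\lambda m}\leq1$, we obtain
\begin{equation}\label{budget}
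\lambda\,\M_\eps\Big(e^{-\lambda m}\,;\ \Phi,\ H_s,H'_{s'}\in[\tfrac14,\tfrac12],\ |x|\leq\eps^{-\delta}\Big)\leq C\eta\,\eps^{-d\delta}.
\end{equation}

We now bound the left side from below, using (F). Fix $a,a'\in[\frac14,\frac12]$ and put $K=\cR[\eps,\eps+a]$. Introduce the events
\begin{eqnarray*}
A&=&\{\cR'^{\,\ell}[\eps,\eps+a']\cap K=\varnothing\},\\
A_1&=&A\cap\{\cR'[\eps,\eps_1]\cap K=\varnothing\}.
\end{eqnarray*}
Let $S$ be the event that the right trees of the second path grafted during $[\eps,\eps_1]$ have total mass at most $\eta$. By the last assertion of (E), $\Phi$ holds on $(A\cap S)\setminus A_1$. We need three estimates, all uniform in $a$ and $a'$.

First, by (A) and (\ref{laplace}), the mass that defines $S$ is independent of $(B,B')$ and is the value at time $\eps_1-\eps$ of a stable subordinator of index $2/D$. Since $\eps_1=o(\eta^{2/D})$, we have $P(S)\to1$.

Second, by (A),
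$$\N_y\big(1-e^{-\lambda\langle{\cal Z},g_{2\eps}(\cdot-B'_\eps)\rangle}\big)\leq C\lambda\,\big(|y-B'_\eps|\vee\sqrt\eps\,\big)^{2-d}.$$
Put $b=(d-2)(\gamma-1)$, and note that $b>2$. We have $(\lambda\eps^{1-d/2})^{\gamma-1}=\eps^{-1+\delta(\gamma-1)}$, so (\ref{laplace}) yields
$$E[e^{-\lambda m}\mid B,B']\geq\exp(-C\eps^{\delta(\gamma-1)}\,\Xi),\qquad\Xi=\frac1\eps\int_0^\infty\Big(1\vee\frac{|B_t-B'_\eps|}{\sqrt\eps}\Big)^{-b}dt.$$
The law of $\Xi$ does not depend on $\eps$. All its moments are finite by Kac's moment formula, because $b>2$ implies $\sup_yE\int_0^\infty(1\vee|B_t-y|)^{-b}dt<\infty$. Hence the event
$$G=\Big\{C\eps^{\delta(\gamma-1)}\Xi\leq\tfrac12,\ \ \sup_{[0,1]}|B|+\sup_{[0,1]}|B'|\leq\eps^{-\delta}\Big\}$$
has probability $1-O(\eps^M)$. On $G$ we have $|x|\leq\eps^{-\delta}$.

Third, by (\ref{laplace}), and by (\ref{many}) applied on $[\eps,\eps_1]$,
\begin{eqnarray*}
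P(A_1)&=&E\Big[\exp\Big(-\int_\eps^{\eps+a'}V_K(B'_t)\,dt-(\gamma-1)\int_\eps^{\eps_1}V_K(B'_t)\,dt\Big)\Big]\\
&\leq&\eps^cP(A)+O(\eps^M).
\end{eqnarray*}

Given $(B,B')$, the variables $\un_A$, $\un_S$ and $e^{-\lambda m}$ are decreasing functions of the Poisson processes of bushes. The Harris inequality \cite[Theorem 20.4]{LP} and the first two estimates give, for small $\eps$,
$$E[e^{-\lambda m};A\cap S\cap G]\geq e^{-1/2}P(S)P(A\cap G)\geq\tfrac12P(A)-O(\eps^M).$$
Subtracting $P(A_1)$, we find that
$$E[e^{-\lambda m};\Phi\cap G]\geq\tfrac14P(A)-O(\eps^M)\geq\tfrac14p_1(\eps)-O(\eps^M).$$
We integrate over $(a,a')$ and compare with (\ref{budget}). This gives
$$p_1(\eps)\leq C\eta\lambda^{-1}\eps^{-d\delta}+O(\eps^M)=C\eps^{\kappa/2-(D+d+1)\delta}+O(\eps^M).$$
Since $\delta$ and $M$ are arbitrary, the first assertion of Theorem \ref{exponents} follows.

\subsection{Strict bounds for the two-sided exponent}

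Fix $M=\kappa+2$. By (\ref{many}),
$$p_\gamma(\eps)=E[e^{-Y_\eps}e^{-(\gamma-1)Y_\eps}]\leq\eps^c\,p_1(\eps)+O(\eps^M).$$
This proves that $\xi>\kappa$.

For the other bound, color the bushes of the second path red or blue, independently and with equal probabilities. Let $K_1(I)$, resp.\ $K_2(I)$, be the union of the ranges of the left trees in the red, resp.\ blue, bushes grafted during $I$. The sets $K_1=K_1([\eps,1])$ and $K_2=K_2([\eps,1])$ are independent and identically distributed given $(B,B')$. Define
$$\nu(K)=\gamma\int_\eps^1V_K(B_t)\,dt.$$
This is the intensity of the bushes of the first path that are grafted during $[\eps,1]$ and meet $K$. Computing avoidance probabilities by conditioning on either path, we get
$$p_{1/2}(\eps)=E[e^{-\nu(K_1)}],\qquad p_1(\eps)=E[e^{-\nu(K_1\cup K_2)}].$$
Moreover,
$$\nu(K_1\cup K_2)=\nu(K_1)+\nu(K_2)-\Delta,$$
where $\Delta$ is the intensity of the bushes that meet both sets. All these quantities are finite a.s.

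We claim that $\Delta$ is at least of order $\log(1/\eps)$ with high probability. Apply Lemma \ref{scales} to
$$F=\gamma\int_{3/2}^2\N_{B_t}\Big(\cR\hbox{ meets both }K_1([\tfrac32,2])\hbox{ and }K_2([\tfrac32,2])\Big)^{\gamma-1}dt.$$
Both sets are non-polar. By (C), a tree has, with positive measure, a subtree above level $1$ that meets the first set and one that meets the second. Thus $F>0$ a.s. After rescaling, $\Delta$ dominates the sum of $\lfloor\log_2(1/\eps)\rfloor$ of the variables $F_j$. Hence, for some $c_1\in(0,1)$,
$$P(\Delta\leq c_1\log(1/\eps))=O(\eps^M).$$

By conditional independence and Jensen's inequality, $E[e^{-\nu(K_1)-\nu(K_2)}]\geq p_{1/2}(\eps)^2$. It follows that
$$p_1(\eps)\geq\eps^{-c_1}\big(p_{1/2}(\eps)^2-O(\eps^M)\big).$$
Since $p_1(\eps)=\eps^{\kappa/2+o(1)}$, we get $p_{1/2}(\eps)^2\leq2\eps^{c_1}p_1(\eps)$ for small $\eps$.

Finally, let $t\in(0,1)$ satisfy $t/2+(1-t)\gamma=1$. By H\"older's inequality,
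$$p_1(\eps)\leq p_{1/2}(\eps)^t\,p_\gamma(\eps)^{1-t}\leq\big(2\eps^{c_1}p_1(\eps)\big)^{t/2}\,p_\gamma(\eps)^{1-t}.$$
Therefore $p_\gamma(\eps)\geq c\,\eps^{-c_2}p_1(\eps)^\gamma$ with $c_2=c_1t/(2-2t)>0$. This gives $\xi<\gamma\kappa$ and completes the proof of Theorem \ref{exponents}. \cq

\section{Cut times and isolated intersections}

In this section we write $p=p_\gamma$ and $\alpha=\xi/2$. By the definition of $\xi$, for every $\delta>0$,
\begin{equation}\label{pupper}
p(\eps)\leq C\eps^{\alpha-\delta},\qquad 0<\eps\leq1.
\end{equation}

\subsection{Cut times of a decorated path}

We say that $t>0$ is a \emph{cut time} if $\cR[0,t)\cap\cR(t,\infty)=\varnothing$. It is a \emph{local cut time} if $\cR[t-a,t)\cap\cR(t,t+a]=\varnothing$ for some $a\in(0,t)$.

\begin{proposition}\label{cuttimes}
\begin{description}
\item{\rm(i)} If $\xi>2$, there are a.s.\ no local cut times. If $\xi\leq2$, the set of local cut times has Hausdorff dimension at most $1-\xi/2$, a.s.
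\item{\rm(ii)} If $\xi<2$, then a.s., for every $T>0$, the set of cut times in $(0,T)$ has Hausdorff dimension $1-\xi/2$.
\end{description}
\end{proposition}

\proof (i) Fix $a>0$ and let $\eps<a/2$. Suppose that a time within $\eps/2$ of $t$ is a local cut time with parameter $a$. Then $\cR[t-a/2,t-\eps]$ and $\cR[t+\eps,t+a/2]$ are disjoint, which has probability $p(2\eps/a)$. By (\ref{pupper}), the expected number of intervals of length $\eps$ needed to cover these local cut times in a bounded set is $O(\eps^{\alpha-1-\delta})$. Both assertions follow.

(ii) We use a second moment argument along a well-chosen sequence of scales. Fix $\delta\in(0,\alpha)$ and $b$ such that $0<b<1-\alpha-4\delta$. The function $p$ is nondecreasing, so the definition of $\xi$ shows that the sequence $2^{n(\alpha+\delta)}p(2^{-n})$, $n\geq0$, is unbounded. It therefore reaches a new maximum infinitely often. We only consider the corresponding values $\eps=2^{-n}$. They satisfy
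\begin{equation}\label{record}
p(r)\leq2\,(r/\eps)^{\alpha+\delta}\,p(\eps)\qquad\hbox{for every }r\geq\eps.
\end{equation}

\noindent{\it First moment.} Extend the decorated path to negative times. For $t\in[\frac13,\frac23]$, let
$$A_t=\{\cR[t-1,t-\eps]\cap\cR[t+\eps,t+1]=\varnothing\},$$
so that $P(A_t)=p(\eps)$. Let $G_t$ be the event that, for every $j\geq1$ and both signs,
$$\sup_{2^{-j}\leq r\leq2^{-j+1}}|B_{t\pm r}-B_{t\pm2^{-j}}|\leq Lj\,2^{-j/2}.$$
The $j$-th condition is independent of the increments of the decorated path on $[t-2^{-j},t+2^{-j}]$. On that interval, $A_t$ implies an event of probability $p(2^j\eps)$. By (\ref{record}), we can fix $L$, independently of $\eps$, so large that
$$P(A_t\setminus G_t)\leq\sum_{j\geq1}Ce^{-cL^2j^2}p(2^j\eps)\leq\tfrac12p(\eps).$$
Thus $A^*_t=A_t\cap G_t$ has probability at least $p(\eps)/2$.

\smallskip
\noindent{\it Second moment.} Let $s<t$ belong to $[\frac13,\frac23]$, and put $r=t-s$. We claim that
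\begin{equation}\label{twopoint}
P(A^*_s\cap A^*_t)\leq C\,p(\eps)^2\,r^{-\alpha-4\delta}.
\end{equation}
If $r\leq2\eps$, this holds because $p(\eps)\geq\eps^{\alpha+\delta}/2$ by (\ref{record}).

Suppose that $r>2\eps$. Restricting $A_s$ and $A_t$ to the time intervals of radius $r/2$ around $s$ and $t$, we get two independent events. Each has probability $p(2\eps/r)\leq Cp(\eps)r^{-\alpha-\delta}$. On $G_t$, we also have
$$|B_{t+r}-B_{s-r}|^2\leq r_1:=Cr^{1-\delta}.$$
These three events depend only on the increments over $[s-r,t+r]$. Finally, $A_t$ implies that $\cR[s-\frac12,s-r]$ and $\cR[t+r,t+\frac12]$ are disjoint.

Given the increments over $[s-r,t+r]$, the last two sets come from independent decorated paths of duration at least $1/6$, started at distance at most $\sqrt{r_1}$. If $r_1<1/12$, discard an initial piece of duration $r_1$ from each of them. By (\ref{gauss}), the difference between the new starting points has a density bounded by $Cg_{4r_1}$. The conditional probability of disjointness is therefore at most $Cp(12r_1)$. This bound is trivial if $r_1\geq1/12$. By (\ref{pupper}), it is at most $Cr^{\alpha-2\delta}$. Multiplying the estimates gives (\ref{twopoint}).

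\smallskip
\noindent{\it Passage to the limit.} Define $\mu_\eps(dt)=p(\eps)^{-1}\un_{A^*_t}\,dt$ on $[\frac13,\frac23]$. Its expected mass is at least $1/6$. By (\ref{twopoint}), its energy $\iint|t-s|^{-b}\mu_\eps(ds)\mu_\eps(dt)$ has bounded expectation, and this energy dominates the square of the mass. By the Paley--Zygmund and Markov inequalities, there is a positive probability that, for infinitely many $\eps$, the mass is at least $1/12$ and the energy is at most a fixed constant. On that event, some weak limit $\mu$ is nonzero and has finite energy.

Suppose that $0\leq s<s'\leq1$ and that $\cR(\{s\})$ meets $\cR(\{s'\})$. Then $\mu_\eps$ does not charge $[s+\eps,s'-\eps]$, so $\mu$ does not charge $(s,s')$. By Frostman's lemma, the set
$${\cal C}=\{t\in[\tfrac13,\tfrac23]:\cR[0,t)\cap\cR(t,1]=\varnothing\}$$
has dimension at least $b$ with positive probability.

Put $K=\cR[0,\frac23]$. Given $B$ and the trees grafted before time $1$, the set $\cR[1,\infty)$ avoids $K$ with probability $\exp(-\gamma\int_1^\infty V_K(B_t)\,dt)$. This is positive a.s. Indeed, $B[1,\infty)$ stays at a positive distance from $K$, and by (\ref{ball}), $V_K$ decays at infinity like $|y|^{-(d-2)(\gamma-1)}$ or faster, with $(d-2)(\gamma-1)>2$. When $\cR[1,\infty)$ avoids $K$, every element of ${\cal C}$ is a cut time.

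Let $E_T$ be the event that the cut times in $(0,T)$ form a set of dimension at least $b$. We have shown that $P(E_1)>0$. By scaling, the event $E_0=\bigcap_{T>0}E_T$ has the same probability. For every $a>0$, the set $\cR[a,\infty)$ is a.s.\ at a positive distance from $0$, by (\ref{ball}). On the other hand, $\cR[0,t]$ shrinks to $\{0\}$ as $t\to0$. Up to a null set, $E_0$ thus depends only on the decorated path on $[0,a]$, for every $a>0$. The zero-one law gives $P(E_0)=1$. We conclude by letting $b$ increase to $1-\alpha$ and using (i). \cq

\subsection{There are no isolated intersections}

\begin{proposition}\label{isolated}
The following holds $\N_0$ a.e. Let $\sigma\neq\sigma'$ satisfy $W_\sigma=W_{\sigma'}$, and let $O$ and $O'$ be neighborhoods of $\sigma$ and $\sigma'$ in $\T$. Then $W(O\setminus\{\sigma\})$ meets $W(O'\setminus\{\sigma'\})$.
\end{proposition}

\proof For $0<a\leq|\sigma|$, let $\T_{\sigma,a}$ be the set of descendants of the ancestor of $\sigma$ at distance $a$. If $\sigma$ is a leaf, these compact sets shrink to $\{\sigma\}$ as $a\to0$.

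We first treat two independent trees. By Theorem \ref{exponents}, we can choose $\beta<1/D$ such that $1/\beta-d/2<\alpha$. Let $E_L$ be the set of pairs $(\omega,\omega')$ that have an $L$-contact, at vertices $\sigma$ and $\sigma'$, such that the images of $\T_{\sigma,2/L}\setminus\{\sigma\}$ and $\T'_{\sigma',2/L}\setminus\{\sigma'\}$ are disjoint.

Take $(s,s')$ in the square $Q$ attached to such a contact. Consider the ancestors of $p_H(s)$ whose distance from $p_H(s)$ lies in $[3L\eps,1/L]$. They are strict ancestors of $p_H(s)\wedge\sigma$, and they lie within distance $2/L$ of $\sigma$. Hence they are contained in $\T_{\sigma,2/L}\setminus\{\sigma\}$, together with the trees grafted on them. The same holds in the second tree. By (\ref{square}) and (F),
$$c_L\,\eps^{1/\beta-d/2}\,\M(E_L)\leq L^2\,p(4L^2\eps).$$
Letting $\eps\to0$ and using (\ref{pupper}), we get $\M(E_L)=0$. Thus $E=\bigcup_{L\geq 2}E_L$, where $L$ runs over the integers, satisfies $\N_0\otimes\N_x(E)=0$ for almost every $x$.

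Now suppose that the statement fails for two vertices $\sigma,\sigma'$ of a single tree. They are leaves by Lemma \ref{multiple}. Choose a rational $q$ with $|\sigma\wedge\sigma'|<q<\min(|\sigma|,|\sigma'|)$. The subtrees above level $q$ that contain $\sigma$ and $\sigma'$ have distinct roots, and after a translation they form a pair in $E$. By (C), the expected number of such pairs of subtrees is
$$\N_0\Big(\iint\ell^q(dv)\,\ell^q(dv')\,\un_{\{v\ne v'\}}\,\big(\N_0\otimes\N_{W_{v'}-W_v}\big)(E)\Big).$$
This vanishes, because $W_{v'}-W_v$ has a density given $\T$. \cq

\section{The topology of the range}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $1<\gamma\leq2$ and $3D/2\leq d<2D$. Then, $\N_0$ a.e., $\cR$ is a locally connected continuum of topological dimension one, and no nonempty open subset of $\cR$ embeds in the plane. Moreover, the following holds $\N_0$ a.e.
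\begin{description}
\item{\rm(i)} If $\xi>2$, and in particular if $d\leq2D-2$, then $\cR$ is homeomorphic to the Menger sponge.
\item{\rm(ii)} If $\xi<2$, and in particular if $d\geq2D-2/\gamma$, then in every nonempty open subset of $\cR$, the cut points and the local cut points of $\cR$ both form sets of Hausdorff dimension $2-\xi$.
\end{description}
\end{theorem}

We rely on the theorem of Anderson \cite{And}: \emph{a locally connected metric continuum of topological dimension one is homeomorphic to the Menger sponge if it has no local cut point and no nonempty open subset that embeds in the plane.} The set $\cR$ is a locally connected continuum, being a continuous image of $[0,\zeta]$. The other properties are the subject of the next three lemmas.

\begin{lemma}\label{dimension}
The topological dimension of $\cR$ is one, $\N_0$ a.e.
\end{lemma}

\proof Connected subsets of an $\R$-tree are convex. A compact subset of $\T$ that contains no nontrivial segment is therefore totally disconnected, and so it has dimension at most zero.

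The set ${\cal D}$ of double points is a countable union of compact sets $F=W(O)\cap W(O')$, where $O$ and $O'$ are disjoint closed balls of $\T$. By Lemma \ref{multiple}, the compact set $O\cap W^{-1}(F)$ consists of leaves, and $W$ maps it bijectively, hence homeomorphically, onto $F$. So $F$ has dimension at most zero. Let ${\cal Q}$ be a countable subset of $\T$ that meets every nontrivial segment. By the countable sum theorem \cite[Theorem 1.3.1]{Eng}, the set ${\cal D}\cup W({\cal Q})$ is zero-dimensional.

By the separation theorem \cite[Theorem 1.2.11]{Eng}, any two disjoint closed subsets of $\cR$ are separated by a closed set $\Sigma\subset\cR$ that avoids ${\cal D}\cup W({\cal Q})$. Since $\Sigma$ avoids ${\cal D}$, it is homeomorphic to the compact set $W^{-1}(\Sigma)$. The latter avoids ${\cal Q}$, so it has dimension at most zero. Hence $\cR$ has dimension at most one. Equality holds because $\cR$ is a nondegenerate continuum. \cq

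\begin{lemma}\label{nonplanar}
Every nonempty open subset of $\cR$ contains a homeomorphic copy of the complete bipartite graph $K_{3,3}$, $\N_0$ a.e.
\end{lemma}

\proof Consider a decorated path, and divide a time interval into eight consecutive equal parts $I_1,\ldots,I_8$. We require that, for each of the pairs
$$(j,k)=(1,8),\ (2,5),\ (3,6),\ (4,7),$$
a tree grafted during $I_j$ meets a tree grafted during $I_k$. Given $B$, these four events are independent, and they have positive probability by (B) and (D). By scaling and independence, the configuration a.s.\ occurs inside every time interval.

Suppose that it occurs along the ancestral line of $v_i$. Let $b_1,\ldots,b_8$ be the grafting vertices, and let $\sigma_1,\ldots,\sigma_8$ be the vertices that realize the four intersections. By Lemma \ref{multiple}, the only identifications made by $W$ on the subtree spanned by $\sigma_1,\ldots,\sigma_8$ are those of the four pairs. The pair $(1,8)$ closes the segment from $b_1$ to $b_8$ into a cycle. The other pairs add three disjoint chords, which join $b_2$ to $b_5$, $b_3$ to $b_6$ and $b_4$ to $b_7$. This graph is a subdivision of $K_{3,3}$.

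Finally, the preimage of a nonempty open subset of $\cR$ contains $\T_{v_i,a}$ for some $i$ and some $a>0$. \cq

\begin{lemma}\label{localcut}
The following holds $\N_0$ a.e. Every local cut point of $\cR$ is the position of a vertex that corresponds to a local cut time on the ancestral line of some $v_i$.
\end{lemma}

\proof Let $z\in\cR$ be a point that is not of this form. For small $r>0$, let $O_r$ be the union of the open balls of radius $r$ around the preimages of $z$. By compactness, the sets $W(O_r)$ form a basis of neighborhoods of $z$ in $\cR$. It is enough to show that $W(O_r)\setminus\{z\}$ is connected. Indeed, suppose that $U$ is a connected open neighborhood of $z$ and that $U\setminus\{z\}$ is the union of two disjoint nonempty open sets. One of them would contain $W(O_r)\setminus\{z\}$ for small $r$, and the other would be both open and closed in $U$.

By Lemma \ref{multiple}, there are three cases.

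If $z$ has a single preimage $\sigma$, which is a leaf or the root, then $O_r\setminus\{\sigma\}$ is connected, and so is its image.

If $z$ has two preimages, they are leaves. The two punctured balls are connected, and their images meet by Proposition \ref{isolated}.

Otherwise, $z$ has a single preimage $\sigma\neq\rho$, which lies in the skeleton. The set $O_r\setminus\{\sigma\}$ then has one lower component and one or several upper components. Fix an upper component and a vertex $v_i$ whose ancestral line passes through it. Along this line, $\sigma$ corresponds to a time $t$ that is not a local cut time. For small $a$, the parts of the tree corresponding to $[t-a,t)$ and $(t,t+a]$ lie in the chosen upper component and in the lower component, respectively. Their images meet. So the image of every upper component meets the image of the lower one, and $W(O_r)\setminus\{z\}$ is connected. \cq

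\noindent{\bf Proof of Theorem \ref{main}.} The first assertion follows from Lemmas \ref{dimension} and \ref{nonplanar}. By Theorem \ref{exponents}, $\kappa\geq2$ implies $\xi>2$, and $\gamma\kappa\leq2$ implies $\xi<2$. This gives the two particular cases.

If $\xi>2$, Proposition \ref{cuttimes}(i) and Lemma \ref{localcut} show that $\cR$ has no local cut point. Assertion (i) then follows from Anderson's theorem.

Suppose that $\xi<2$. By Kaufman's theorem \cite[Theorem 9.28]{MP}, Brownian motion doubles the Hausdorff dimension of all time sets simultaneously. Hence, by Proposition \ref{cuttimes}(i) and Lemma \ref{localcut}, the set of local cut points has dimension at most $2-\xi$.

Conversely, read the tree from $v_i$ as a decorated path on $[0,a]$, where $a=|v_i|$. Let $t\in(0,a)$ be such that $\cR[0,t)\cap\cR(t,a]=\varnothing$ and no tree is grafted at time $t$. The second condition excludes only countably many times. Then $\cR$ is the union of the two nondegenerate compact sets $\cR[0,t]$ and $\cR[t,a]$, which meet only at $B_t$. So $B_t$ is a cut point. By Proposition \ref{cuttimes}(ii) and Kaufman's theorem, every neighborhood of $W_{v_i}$ contains a set of cut points of dimension $2-\xi$. The points $W_{v_i}$ are dense in $\cR$, and cut points are local cut points, so (ii) follows. \cq

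We now specialize to $\gamma=2$. As for Brownian cut times, the question of cut points can also be asked on the tree. Call $\sigma\in\T$ a \emph{cut vertex} if the components of $\T\setminus\{\sigma\}$ can be divided into two nonempty families whose images under $W$ are disjoint.

\begin{corollary}\label{quadratic}
Let $\gamma=2$. The following holds $\N_0$ a.e.
\begin{description}
\item{\rm(i)} If $d=6$, the range is homeomorphic to the Menger sponge.
\item{\rm(ii)} If $d=7$, the range has topological dimension one. Its cut points form a dense set of Hausdorff dimension $2-\xi(2,7)\in(0,1)$.
\item{\rm(iii)} For every $d\geq1$, cut vertices exist if and only if $d\geq7$.
\end{description}
\end{corollary}

\proof Here $D=4$, so (i) and (ii) follow from Theorems \ref{exponents} and \ref{main}. Cut vertices exist for $d=7$ by the preceding proof, and for $d\geq8$ because $W$ is injective. For $d=6$, the proof of Lemma \ref{localcut} shows that, at every vertex of the skeleton other than the root, the image of each upper component meets the image of the lower one. This property is preserved by projection onto the first $d$ coordinates, which settles all dimensions $d\leq6$. \cq

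By scaling, the corollary also holds under $\N_0(\,\cdot\mid\zeta=1)$, that is, for the support of integrated super-Brownian excursion.

\subsection{Open problems}

The first problem is the topological type of $\cR$ for $D\leq d<3D/2$. In the quadratic case, this means $d=4$ and $d=5$. The main obstacle is Lemma \ref{dimension}. When triple points exist, we cannot exclude that the intersection of two independent ranges contains a nontrivial continuum. This resembles the question of whether the support of super-Brownian motion at a fixed time is totally disconnected in dimensions two and three \cite[Section III.6]{Per02}, which our method does not answer.

Second, Theorem \ref{exponents} does not decide whether $\xi>2$ when $2D-2<d<2D-2/\gamma$, and we do not know what happens if $\xi=2$.

Finally, it is natural to ask whether two independent copies of the range are homeomorphic when $\gamma=2$ and $d=7$.

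\end{document}
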